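\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{CP}^2}
\newcommand{\F}{{\cal F}}
\newcommand{\Area}{\mathrm{Area}}
\begin{document}
\centerline{\Large\bf Minimal Surfaces with Parallel Flux}
\centerline{\Large\bf and Quadratic Area Growth in $\R^3$}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In 1993 P\'erez and Ros showed that the plane and the catenoid are the only complete embedded minimal surfaces of finite total curvature with vertical flux. The One-Flux Conjecture of Meeks, P\'erez and Ros asks for a classification with no hypothesis on curvature or topology. We prove this conjecture for surfaces of quadratic area growth. In fact, any complete immersed minimal surface with such growth has either finite total curvature or two linearly independent flux vectors. Moreover, a minimal surface in a punctured ball extends across the puncture whenever its flux vectors are parallel or form a discrete group, whatever its genus.
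\end{abstract}

\noindent{\bf 1. Introduction}

The flux of a closed curve on a minimal surface is the integral of its unit conormal. These vectors form a subgroup $\F$ of $\R^3$, and embedded surfaces with small $\F$ are very rare. L\'opez and Ros \cite{LR} discovered a deformation which is available when all flux vectors are vertical. With it they proved that a complete embedded minimal surface of genus zero and finite total curvature is a plane or a catenoid. P\'erez and Ros \cite{PR} then replaced genus zero by vertical flux, still for finite total curvature. Earlier, Choi, Meeks and White \cite{CMW} had shown that $\F\ne0$ for any properly embedded example with more than one end.

Meeks, P\'erez and Ros proposed a general statement, the {\it One-Flux Conjecture} (see the final chapter of \cite{MP}). It says that a complete embedded minimal surface whose group $\F$ has rank at most one is a plane, a catenoid, a helicoid, a Riemann example or a doubly periodic Scherk surface. The classifications of planar domains in \cite{MPR} and of doubly periodic surfaces with quotient of genus zero in \cite{LM} support this list. However, each of them starts from a restriction on the topology, and so does \cite{PR}.

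In this paper we settle the conjecture for surfaces of quadratic area growth. We assume nothing about the genus, the ends or the curvature, and the surface need not be proper. The full conjecture remains open. In particular, its last three examples have cubic area growth and are outside the scope of our theorem.

Together with finite topology, quadratic area growth implies finite total curvature (see \cite{Ch}). By itself it does not, as one sees from Scherk's singly periodic surfaces and Karcher's saddle towers \cite{Ka}. Surfaces with the area growth of two planes are treated by Meeks and Wolf \cite{MW} and by Bi \cite{Bi}. Here the density at infinity is arbitrary. We show that infinite topology is only possible if $\F$ spans at least a plane. For Scherk's singly periodic surfaces it spans exactly a plane, so this cannot be improved.

Our proof starts from the observation behind \cite{LR}: if the flux is vertical, then both horizontal coordinates have single-valued harmonic conjugates. They define a holomorphic curve in $\C^2$, which at first need not be proper. We shall see that it is proper and that its Fubini--Study area is finite. The passage from finite area to algebraic behaviour at infinity is classical, and due to Stoll \cite{St} and Bishop \cite{B}.

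The same curve is useful near an isolated singularity. The conjecture of Gulliver and Lawson, as stated in \cite{MP}, says that a properly embedded minimal surface in a punctured Euclidean ball extends smoothly across the centre. For finite topology see \cite{G}. We obtain it under a hypothesis on the flux alone.

We say that the flux is {\it parallel} if $\F$ lies in a line. This includes every group of rank at most one. Our results are the following.

{\bf Theorem 1.1.} {\it Let $X:M\to\R^3$ be a complete minimal immersion with compact, possibly empty, boundary. Suppose that it has parallel flux and quadratic area growth. Then:

i) Its total curvature is finite. In particular, $M$ has finite genus and finitely many ends;

ii) If $\partial M=\emptyset$, then its density at infinity $\Theta$ is an integer and
\[
\int_M|K|\,dA\le2\pi\,\Theta(\Theta-1);
\]

iii) If $\partial M=\emptyset$ and $X$ is injective, then $X(M)$ is a plane or a catenoid.

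\noindent Moreover, every middle end of a properly embedded minimal surface with parallel flux is planar or catenoidal, regardless of the area growth of the whole surface.}

{\bf Theorem 1.2.} {\it Let $X:M\to\{x\in\R^3:0<|x|\le1\}$ be a proper minimal immersion which takes $\partial M\ne\emptyset$ into the unit sphere. Suppose that the closure of $\F$ contains no plane through the origin. This holds, for instance, if $\F$ is parallel or discrete. Then $M$ is conformally a compact surface with finitely many punctures, and $X$ extends across them as a branched minimal immersion. If $X$ is injective, then the closure of $X(M)$ is a smooth embedded minimal surface.}
\bigskip

\noindent{\bf 2. Preliminaries}

Here we fix the notation and collect the known results to be used. The surface $M$ is connected and oriented. For a one-sided surface, the flux is by definition that of its oriented double cover. General references are \cite{HK} and \cite{O} for minimal surfaces, and \cite{C} for analytic sets.

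{\bf Theorem 2.1.} (Weierstrass representation.) {\it Let $X=(x_1,x_2,x_3)$ be a conformal minimal immersion and $\phi_j=2\partial x_j$. These forms are holomorphic, and
\begin{equation}\label{null}
\phi_1^2+\phi_2^2+\phi_3^2=0,\qquad
ds^2=\tfrac12\bigl(|\phi_1|^2+|\phi_2|^2+|\phi_3|^2\bigr).
\end{equation}
Unless $X$ is flat, the stereographic projection $g$ of its Gauss map and the form $dh=\phi_3$ satisfy
\begin{equation}\label{W}
\phi_1-i\phi_2=dh/g,\qquad\phi_1+i\phi_2=-g\,dh.
\end{equation}
The integral of $|K|$ is the spherical area of $g$, counted with multiplicity.}

{\bf Definition 2.1.} The {\it flux} of a cycle $\gamma$ in $M$ is $F(\gamma)=\mathrm{Im}\int_\gamma(\phi_1,\phi_2,\phi_3)$, and $\F=F(H_1(M,\mathbb Z))$. Since $F(\gamma)$ is the integral of a unit vector, $|F(\gamma)|\le\mathrm{length}(\gamma)$.

{\bf Definition 2.2.} We write $B(p,t)$ for the open {\it intrinsic} ball of centre $p$ and radius $t$. Fix $o\in M$ and put $B_t=B(o,t)$. A complete $M$ has {\it quadratic area growth} if $\Area(B_t)\le Ct^2$ for some $C$ and all $t\ge1$.

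Since $X(B_t)$ lies in a Euclidean ball of radius $t$, this condition follows from the usual extrinsic one.

{\bf Theorem 2.2.} (Monotonicity.) {\it As long as $B(p,t)$ is relatively compact in the interior of $M$, the ratio $\Area(B(p,t))/\pi t^2$ is nondecreasing in $t$ and at least $1$.}

Indeed, let $A(t)$ be this area. Integration of $\Delta|X-X(p)|^2=4$, with $|X-X(p)|\le t$ on the ball, gives $2A\le tA'$ for almost every $t$. For a complete surface without boundary, the limit $\Theta$ of the ratio is the {\it density at infinity}. In this case it is enough to check Definition 2.2 along one divergent sequence of radii.

{\bf Theorem 2.3.} (See \cite{JM}, \cite{O} and \cite{S}.) {\it A complete minimal surface with compact boundary and finite total curvature is properly immersed, and is conformally a finitely punctured compact surface. Each embedded end is a graph of the form $a\log|x|+b+O(|x|^{-1})$ over the exterior of a disc in some plane. Its flux is normal to that plane and has length $2\pi|a|$. If the surface is embedded, all these planes are parallel.}

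Such an end is called {\it planar} if $a=0$, and {\it catenoidal} otherwise.

{\bf Theorem 2.4.} (P\'erez--Ros \cite{PR}, after \cite{LR}; see also \cite{HK}.) {\it A complete embedded minimal surface without boundary, with finite total curvature, horizontal ends and only vertical flux vectors, is a plane or a catenoid.}

The ends of a properly embedded minimal surface with more than one end are ordered by height \cite{FM}. An end which is neither the highest nor the lowest is a {\it middle end}.

{\bf Theorem 2.5.} (Collin--Kusner--Meeks--Rosenberg \cite{CKMR}.) {\it Every middle end has a proper representative $E$ with compact boundary such that $\Area(E\cap\{|x|\le t\})\le Ct^2$ for some $C$ and all $t\ge1$.}

By an {\it analytic curve} in a complex manifold we mean a closed analytic subset of pure dimension one.

{\bf Theorem 2.6.} {\it Let $U$ be a Hermitian complex manifold.

a) {\rm(Remmert.)} The image of a Riemann surface under a proper holomorphic immersion into $U$ is an analytic curve.

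b) {\rm(Bishop \cite{B}.)} Let $Y\subset U$ be a closed analytic subset, and $V$ an analytic curve of finite area in $U\setminus Y$. Then the closure of $V$ in $U$ is an analytic curve.

c) {\rm(Normalisation.)} For an analytic curve $V\subset U$ there are a possibly disconnected Riemann surface $\hat V$ and a proper holomorphic surjection $\nu:\hat V\to V$ with finite fibres, which is biholomorphic over the regular points. Every holomorphic immersion of a Riemann surface into $U$ with image in $V$ lifts to $\hat V$.}
\bigskip

\noindent{\bf 3. The holomorphic curve $\Phi$ and its area}

In this section and the next, $X$ is as in Theorem 1.1. We may suppose that $M$ is not compact and, after a rotation, that its flux is vertical. The real periods of $\phi_1$ and $\phi_2$ vanish because $X$ is well defined. Their imaginary periods vanish by Definition 2.1. Hence
\[
\Phi=(f_1,f_2):M\to\C^2,\qquad f_j(p)=\int_o^p\phi_j,
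\]
is a single-valued holomorphic map. From (\ref{null}) we have $|\phi_3|^2\le|\phi_1|^2+|\phi_2|^2$, and therefore
\begin{equation}\label{qi}
ds^2\le|d\Phi|^2\le2\,ds^2.
\end{equation}
Thus $\Phi$ is an immersion, and it is $\sqrt2$-Lipschitz for the intrinsic distance.

Now consider $w=\log(1+|\Phi|^2)$. In a holomorphic coordinate $\zeta$,
\[
w_{\zeta\bar\zeta}=\frac{(1+|\Phi|^2)|\Phi'|^2-|\langle\Phi',\Phi\rangle|^2}{(1+|\Phi|^2)^2}
\ge\frac{|\Phi'|^2}{(1+|\Phi|^2)^2}.
\]
Together with (\ref{qi}), this gives for the Laplacian of $M$
\begin{equation}\label{lap}
\Delta w\ge\frac{4}{(1+|\Phi|^2)^2}.
\end{equation}
Moreover, $\frac14\Delta w\,dA$ is the pull-back by $\Phi$ of the Fubini--Study area form of $\PP$. We are going to prove that
\begin{equation}\label{mass}
\int_M\Delta w\,dA<\infty.
\end{equation}

For this we use the standard logarithmic cut-off. Let $\rho$ be the intrinsic distance to $o$, and take $T\ge3$ so large that $\partial M\subset B_{\sqrt T}$. On the closure of $B_T$ we have $0\le w\le\log(1+2T^2)\le3\log T$. So there the function $v=6\log T-w$ satisfies
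\begin{equation}\label{v}
3\log T\le v\le6\log T.
\end{equation}
Define $\chi=1$ on $B_{\sqrt T}$, $\chi=0$ outside $B_T$, and $\chi=2-2\log\rho/\log T$ in between. By completeness, $\chi$ has compact support. With $A(t)=\Area(B_t)\le Ct^2$, an integration by parts gives
\begin{equation}\label{cut}
\int_M|\nabla\chi|^2dA\le\frac4{\log^2T}\int_{\sqrt T}^T\frac{dA(t)}{t^2}
\le\frac{4C(1+\log T)}{\log^2T}\le\frac{8C}{\log T}.
\end{equation}

Put $b=\int_{\partial M}|\nabla w|\,ds$, which does not depend on $T$. We apply the divergence theorem to $\chi^2\nabla w/v$. Since $\nabla v=-\nabla w$, it yields
\begin{align*}
\int_M\chi^2\frac{\Delta w}{v}\,dA
&\le\int_M\Bigl(-\chi^2\frac{|\nabla w|^2}{v^2}
-2\chi\frac{\langle\nabla\chi,\nabla w\rangle}{v}\Bigr)dA+\frac b{3\log T}\\
&\le\int_M|\nabla\chi|^2dA+\frac b{3\log T}.
\end{align*}
From (\ref{v}), (\ref{cut}) and $\Delta w\ge0$ we get
\[
\int_{B_{\sqrt T}}\Delta w\,dA\le48C+2b.
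\]
Letting $T\to\infty$ proves (\ref{mass}).

Let us now see that $\Phi$ is {\it proper}. Otherwise there would be a divergent sequence $p_n\in M$ and a constant $a$ with $|\Phi(p_n)|\le a$. By completeness we may suppose that the balls $B(p_n,1)$ are pairwise disjoint and far from $\partial M$. Each of them has area at least $\pi$ by Theorem 2.2, and $|\Phi|\le a+\sqrt2$ on it. By (\ref{lap}), each one contributes at least
\[
\frac{4\pi}{\bigl(1+(a+\sqrt2)^2\bigr)^2}
\]
to the integral in (\ref{mass}), which is a contradiction.
\bigskip

\noindent{\bf 4. The compact Riemann surface and the Weierstrass data}

The following fact will be needed for both theorems.

{\bf Lemma 4.1.} {\it Let $V$ be an analytic curve in $U$ and $Z\subset V$ a finite set. Let $\Phi:N\to U$ be a holomorphic immersion of a possibly disconnected Riemann surface, which maps $N$ properly into $V\setminus Z$. Then $N$ contains finitely many disjoint closed punctured discs with two properties. First, $\Phi$ extends holomorphically to each puncture, with value in $Z$. Second, their union contains $\Phi^{-1}(W)$ for some neighbourhood $W$ of $Z$. This remains true, with a smaller $W$, if the discs are shrunk.}

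To prove it, write $\Phi=\nu\circ\psi$ according to Theorem 2.6(c). The map $\psi:N\to\hat V\setminus\nu^{-1}(Z)$ is proper, and it is unbranched because $\Phi$ is an immersion. Take small disjoint closed discs around the finitely many points of $\nu^{-1}(Z)$. Over each of them, minus its centre, $\psi$ is a finite covering, possibly empty. Each component of this covering is a punctured disc on which $\psi$ has the form $\zeta\mapsto\zeta^k$. This gives the first property. Since $\nu$ is proper, it takes the complement of the open discs to a closed set which misses $Z$, and this gives the second. The discs in $\hat V$ were arbitrarily small, so the lemma follows.

We return to the map of Section 3. Let $L$ be the line at infinity in $\PP$. Choose $a>0$ larger than $|\Phi|$ on $\partial M$, and put
\[
U=\PP\setminus\{z\in\C^2:|z|\le a\},\qquad N=\{p\in M:|\Phi(p)|>a\}.
\]
Since $\Phi:N\to U\setminus L$ is proper, its image is an analytic curve in $U\setminus L$. Its Fubini--Study area is finite by (\ref{mass}). Hence its closure $V$ in $U$ is an analytic curve, by Theorem 2.6(b). No irreducible component of $V$ lies in $L$, because $V\setminus L$ is dense in $V$. Therefore the compact set $Z=V\cap L$ is finite.

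Along any divergent sequence of $M$ we have $|\Phi|\to\infty$, so the images accumulate only on $Z$. By Lemma 4.1, $M$ is the union of a compact set and finitely many closed punctured discs. Namely,
\[
M=\overline M\setminus\{p_1,\dots,p_s\},
\]
where $\overline M$ is compact and $f_1,f_2$ are meromorphic on it. If $X$ is not flat, then (\ref{W}) gives
\begin{equation}\label{g}
g^2=-\frac{df_1+i\,df_2}{df_1-i\,df_2}.
\end{equation}
Consequently $g$ extends meromorphically to $\overline M$, and so does $dh$. The spherical area of $g$ is then finite. This proves item (i) of Theorem 1.1.

Now suppose that $\partial M=\emptyset$, and let $m_j\ge1$ be the order of the pole of $\Phi$ at $p_j$. By (\ref{null}) and (\ref{qi}), in a coordinate centred at $p_j$ we have
\[
ds=(c_j+o(1))\,|\zeta|^{-m_j-1}|d\zeta|,\qquad c_j>0.
\]
On this end the distance to $o$ is asymptotic to $c_j|\zeta|^{-m_j}/m_j$, and the part within distance $t$ has area $(m_j+o(1))\pi t^2$. Hence
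\[
\Theta=m_1+\dots+m_s.
\]

The inequality in item (ii) is clear for a flat surface, so let $g$ be nonconstant. The image of $\overline M$ in $\PP$ is an irreducible algebraic curve. Its affine equation is $P(z_1,z_2)=0$, with $P$ irreducible of some degree $n$. A generic line meets it in $n$ distinct affine points, whereas a nonconstant function $\alpha f_1+\beta f_2+\gamma$ has at most $\Theta$ poles, and so at most $\Theta$ zeros. Thus $n\le\Theta$.

Write $P_k=(\partial P/\partial z_k)\circ\Phi$. These two functions do not both vanish identically, and $P_1\,df_1+P_2\,df_2=0$. From (\ref{g}),
\[
g^2=-\frac{P_2-iP_1}{P_2+iP_1}.
\]
The poles of both numerator and denominator are bounded by the same divisor $(n-1)\sum m_jp_j$. It follows that
\[
2\deg(g)\le(n-1)\Theta\le\Theta(\Theta-1).
\]
Since $\int_M|K|\,dA=4\pi\deg(g)$, item (ii) is proved. Equality holds for the catenoid, where $\Theta=2$ and the curve $P=0$ is a conic.

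REMARK: For immersed surfaces, quadratic growth cannot be relaxed. Let $\omega(t)\to\infty$, and choose $1\le t_1<t_2<\dots\to\infty$ with $\omega\ge16\pi(2n+1)$ on $[t_n,\infty)$. Take $M=\C$, $o=0$ and
\[
g=\sum_{k\ge1}(\zeta/4t_k)^k,\qquad dh=2g\,d\zeta.
\]
The metric $ds=(1+|g|^2)|d\zeta|$ is complete and $\F=0$. The total curvature is infinite because $g$ is transcendental. The $n$-th partial sum $g_n$ defines in the same way a surface of density $2n+1$. On $|\zeta|\le t_{n+1}$ we have $|g-g_n|\le1/3$, so there the two length elements differ by a factor smaller than $2$. Since $B_t\subset\{|\zeta|<t\}$, Theorem 2.2 gives
\[
\Area(B_t)\le16\pi(2n+1)t^2\le\omega(t)t^2\qquad\text{for }t_n\le t\le t_{n+1}.
\]
\medskip

\noindent{\bf 5. Isolated singularities}

In this section $X$ is as in Theorem 1.2, and again we may suppose that $M$ is not compact. Put $r=|X|$ and $M_t=\{r\le t\}$. We first show that $M_t$ is intrinsically small, for which no hypothesis on the flux is needed.

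On $M$ we have $\Delta r^2=4$ and $\Delta\log r=2(1-|\nabla r|^2)/r^2\ge0$. For a regular value $t<1$ of $r$, let $J(t)=\int_{\{r=t\}}|\nabla r|\,ds$. If $t'<t$ are regular values, the divergence theorem on the compact set $\{t'\le r\le t\}$ gives
\[
2\,\Area\{t'\le r\le t\}=tJ(t)-t'J(t'),\qquad J(t')/t'\le J(t)/t.
\]
Therefore $\Area(M_t)\le Ct^2$ for some $C$ and all $t\le1$.

Take $t\le1/4$ and a point $p$ of the shell $\{t/2\le r\le t\}$. The ball $B(p,t/4)$ lies in $\{t/4<r<5t/4\}$, and by Theorem 2.2 its area is at least $\pi t^2/16$. So at most $q$ such balls can be pairwise disjoint, where $q\ge25C/\pi$ is a fixed integer. By taking a maximal disjoint family, we cover the shell with at most $q$ balls of radius $t/2$ centred in it.

We do the same for $t/2,t/4,\dots$ and get a cover of $M_t$ by open balls whose diameters add up to at most $2qt$. Any two points of a connected subset of $M_t$ are joined by a finite chain of distinct balls of this cover. Hence:

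(a) Every connected subset of $M_t$ has diameter at most $2qt$ in $M$.

\noindent Each point of $M_t$ is joined to the first shell inside $M_t$, as one sees by following a path towards $\partial M$. Together with (a), this gives:

(b) The set $M_t$ is covered by at most $q$ intrinsic balls of radius $(2q+1)t$ centred in $M_t$.

Now we use the flux. A closed subgroup of $\R^3$ is the direct sum of a linear subspace and a discrete subgroup of a complementary subspace. For the closure of $\F$, the linear part has dimension at most one. After a rotation, there is then an $\varepsilon>0$ such that all flux vectors shorter than $\varepsilon$ are vertical. Fix $\tau\le1/4$ with $(4q+3)\tau<\varepsilon$, and let $\gamma$ be a loop in $M_\tau$. Divide it into arcs of length at most $\tau$. By (a), we can join the division points to one of them by paths in $M$ of length at most $(2q+1)\tau$. In this way $\gamma$ becomes a sum of loops shorter than $\varepsilon$, and so $F(\gamma)$ is vertical.

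Consequently $\Phi=\int(\phi_1,\phi_2)$ is well defined on each component of $\{r<\tau\}$, and it satisfies (\ref{qi}). For small $t$ the balls in (b) lie in $\{r<\tau\}$. Thus $\Phi(M_t)$ is covered by $q$ balls of $\C^2$ with radius $\sqrt2(2q+1)t$. It follows that
\[
Z=\bigcap_{0<t<\tau}\overline{\Phi(M_t)}
\]
has at most $q$ points, and that any neighbourhood of $Z$ contains $\Phi(M_t)$ for $t$ small enough.

The set $\Phi^{-1}(Z)$ is discrete, hence countable. So we can choose $\sigma<\tau$ such that the compact set $\Phi(\{r=\sigma\})$ misses $Z$. Let $U$ be an open neighbourhood of $Z$ in $\C^2$ which is disjoint from that compact set, and put
\[
N=\{r<\sigma\}\cap\Phi^{-1}(U\setminus Z).
\]
The map $\Phi:N\to U\setminus Z$ is proper. Indeed, take a sequence in $N$ whose images converge in $U\setminus Z$. By the definition of $Z$, the function $r$ stays away from zero along it. A subsequence then converges in $M_\sigma$, and the limit is not in $\{r=\sigma\}$ by the choice of $U$.

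By (\ref{qi}), the area of $\Phi(N)$ is at most $2C\sigma^2$. Theorem 2.6 shows that its closure in $U$ is an analytic curve, and this curve contains $Z$. So we can apply Lemma 4.1. On each of the resulting punctured discs $X$ is bounded and harmonic, and therefore it extends harmonically to the puncture.

Call a disc {\it central} if this extension vanishes at the puncture. Central discs are closed subsets of $M$. We shrink the other discs, so that $r$ is bounded away from zero on them. For small $t$, the central discs then contain $\{r<t\}\setminus\Phi^{-1}(Z)$, and being closed they contain all of $\{r<t\}$.

Thus $M$ is the union of a compact set and finitely many closed punctured discs. The extension of $X$ to the punctures is harmonic and weakly conformal, namely a branched minimal immersion. This proves the first assertion of Theorem 1.2.
\bigskip

\noindent{\bf 6. Embeddedness}

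So far we have not used that $X$ is injective. Suppose now that this holds in Theorem 1.1, with $\partial M=\emptyset$. By Section 4 the total curvature is finite. According to Theorem 2.3, we may rotate the surface so that all its ends are graphs over the horizontal plane.

If they are all planar, then $x_3$ is a bounded harmonic function on a finitely punctured compact surface. It is constant, and $X(M)$ is a plane. Otherwise there is a catenoidal end, whose flux is vertical and not zero. Since $\F$ lies in a line, every flux vector is vertical, and Theorem 2.4 shows that $X(M)$ is a catenoid. This proves item (iii).

Orientability is no restriction here. If a complete embedded one-sided surface satisfied our hypotheses, then item (i) and Theorem 2.3, applied to its double cover, would make it proper. But a properly embedded surface without boundary in $\R^3$ is two-sided.

Next suppose that $X$ is injective in Theorem 1.2. On a central disc, after a rotation, we have
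\[
x_1+ix_2=c\,\zeta^m+O(|\zeta|^{m+1}),\qquad x_3=O(|\zeta|^{m+1}),
\]
where $c\ne0$, $m\ge1$, and the expansions may be differentiated. Near the puncture, $(x_1,x_2)$ is therefore a connected $m$-fold covering of a small punctured disc. By injectivity, the $m$ points of each fibre have distinct heights. The highest one defines a continuous section of the covering, which forces $m=1$. So each central disc extends to a smooth embedded minimal disc through the origin.

There cannot be two of them, for they would meet only at the origin. If they were transverse, they would meet along a curve. If they were tangent, they would be graphs whose difference has one sign on a punctured disc and vanishes at its centre, against the maximum principle. This completes the proof of Theorem 1.2.

We finish with the last assertion of Theorem 1.1. Let $S$ be any properly embedded minimal surface with parallel flux, and let $E$ be a connected representative of a middle end, as in Theorem 2.5. It is complete, has compact boundary and has quadratic area growth. Its flux is parallel because its cycles are cycles of $S$. By item (i) its total curvature is finite, and by Theorem 2.3 the end is planar or catenoidal. In particular, if the One-Flux Conjecture has a properly embedded counterexample with more than one end, then its top or its bottom end must have more than quadratic area growth.

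\end{document}
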